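# Spectral Galerkin limits of the three-dimensional Navier–Stokes equations are suitable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak solution of the three-dimensional Navier–Stokes equations obtained by the Galerkin method with Stokes eigenfunctions satisfies the local energy inequality. This holds on the torus, where the scheme is the Fourier–Galerkin method with modes $|k|\le N$. It also holds, up to the boundary, in every smooth bounded domain with no-slip conditions. No regularization of the scheme and no assumption on the limit are needed. On the torus the error in the local energy balance is $O(N^{-1/4})$. Suitability persists under time discretization by the $\theta$-method, with no restriction on the time step.

## 1. Introduction

### 1.1. The problem

Let $\Omega$ be either $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ or a bounded connected open subset of $\mathbb R^3$ with smooth boundary $\Gamma$. We consider
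$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0,\qquad u(0)=u_0,$$
with zero mean in the first case and $u|_\Gamma=0$ in the second.

Let $H\subset L^2$ and $V\subset H^1$ be the usual spaces of solenoidal fields. Let $\mathbb P:L^2\to H$ be the orthogonal projection and $A=-\mathbb P\Delta$ the Stokes operator. We assume $u_0\in H$ and $f\in L^2(0,T;H)$. The norm and inner product of $L^2(\Omega)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. The norm of $L^s(\Omega)$ is $\|\cdot\|_s$, and $L^rY$ means $L^r(0,T;Y)$.

For an interval $I$, put $E_I=\mathbf 1_I(A^{1/2})\mathbb P$. Let $P_N$ be any orthogonal projection with
$$E_{[0,N)}\le P_N\le E_{[0,N]},$$
and put $Q_N=\mathbb P-P_N$. These projections commute with $A$. The definition includes the projection onto the first $m$ Stokes eigenfunctions, for any $m$. On the torus it includes the Fourier cutoff $|k|\le N$. The Galerkin approximation solves
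$$\partial_tu_N+Au_N+P_NF_N=0,\qquad F_N=u_N\cdot\nabla u_N-f,\qquad u_N(0)=P_Nu_0. \tag{1.1}$$
The energy identity gives
$$\|u_N\|_{L^\infty L^2}+\|\nabla u_N\|_{L^2L^2}+\|F_N\|_{L^2L^1}\le C. \tag{1.2}$$

As $N\to\infty$, the family $u_N$ is precompact in $L^2H$, and every limit $u$ is a Leray–Hopf solution [14, 21]. By [20, 8] there is an associated pressure such that, for all $t_0>0$,
$$\partial_tu,\ \nabla^2u,\ \nabla p\in L^r(t_0,T;L^s),\qquad \tfrac2r+\tfrac3s=4,\quad 1<r<2. \tag{1.3}$$

For $\phi\in C_c^\infty((0,T)\times\overline\Omega)$ set
$$\mathcal R[u,p](\phi)=\iint \frac{|u|^2}2(\partial_t\phi+\Delta\phi)+\Big(\frac{|u|^2}2+p\Big)u\cdot\nabla\phi+\phi\, f\cdot u .$$
The solution is *suitable* if it satisfies the local energy inequality
$$\iint\phi\,|\nabla u|^2\le\mathcal R[u,p](\phi)\qquad\text{for all such }\phi\ge0. \tag{1.4}$$
This is the hypothesis of the partial regularity theory of Scheffer [17] and Caffarelli, Kohn and Nirenberg [5].

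### 1.2. Previous results

Whether Galerkin limits are suitable has been asked since [5] and the work of Beirão da Veiga [1]. The best results known to us are the following.

* Guermond [10, 11] proved suitability for spaces with a *discrete commutator property*, such as finite elements, with periodic or no-slip conditions. Fourier spaces do not have this property.
* Berselli, Fagioli and Spirito [2] extended the periodic finite element result to the $\theta$-method in time. They list as open both the Fourier–Galerkin problem and the extension of their fully discrete result to no-slip conditions.
* For the Fourier–Galerkin method, Biryuk, Craig and Ibrahim [4] obtained a conditional result, which links the question to the global energy equality.
* Unconditional results for Fourier methods require a modification of the equations, such as spectral hyperviscosity [12] or a Voigt term [3].

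### 1.3. New results

**Theorem 1.** *Let $\Omega$ be $\mathbb T^3$ or a smooth bounded domain. Suppose that solutions of (1.1) converge to $u$ in $L^2H$ along a sequence $N\to\infty$. Then, along the same sequence,*
$$\lim\iint\phi\,|\nabla u_N|^2=\mathcal R[u,p](\phi)\qquad\text{for all }\phi\in C_c^\infty((0,T)\times\overline\Omega). \tag{1.5}$$
*In particular, every spectral Galerkin limit is suitable.*

Inequality (1.4) follows from (1.5) by weak lower semicontinuity. In fact (1.5) identifies the defect in (1.4) as the weak limit of $|\nabla(u_N-u)|^2$. Combining the theorem with [5], and with [18] at the boundary, gives the following.

**Corollary.** *If $f=0$, the singular set in $(0,T)\times\overline\Omega$ of every spectral Galerkin limit has zero one-dimensional parabolic Hausdorff measure.*

On the torus there is a rate.

**Theorem 2.** *Let $\Omega=\mathbb T^3$, and let $p_N$ be the mean-zero solution of $-\Delta p_N=\operatorname{div}(u_N\cdot\nabla u_N)$. For every $\phi\in C_c^\infty((0,T)\times\mathbb T^3)$ and $N\ge64$,*
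$$\Big|\iint\phi\,|\nabla u_N|^2-\mathcal R[u_N,p_N](\phi)\Big|\le CN^{-1/4},$$
*where $C$ depends only on $\phi$, $\|u_0\|$ and $\|f\|_{L^2L^2}$.*

The next result treats the time discretization of [2].

**Theorem 3.** *Let $\Omega$ be as in Theorem 1, and let $f=0$, $u_0\in V$ and $\theta\in(\frac12,1]$. For a time step $\tau$ with $T/\tau\in\mathbb N$, let $u^0=P_Nu_0$, and let $u^j\in\operatorname{Ran}P_N$ solve*
$$\frac{u^j-u^{j-1}}\tau+Au^{j,\theta}+P_N(u^{j,\theta}\cdot\nabla u^{j,\theta})=0,\qquad u^{j,\theta}=\theta u^j+(1-\theta)u^{j-1}.$$
*Let $N\to\infty$ and $\tau\to0$ in any manner. Then the step functions with values $u^{j,\theta}$ are precompact in $L^2H$, and every limit is a suitable Leray–Hopf solution.*

The proofs rest on a linear statement.

**Theorem 4.** *Let $\Omega$ be as in Theorem 1.*

*(a) For $\lambda\ge1$ and $G\in L^2$, we have $\|E_{[\lambda,\lambda+1]}G\|_\infty\le C\lambda\|G\|$.*

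*(b) For all $L\ge1$ and $\varepsilon>0$ there is $N_0$ such that, for $N\ge N_0$ and $G\in L^2$,*
$$\|E_{[N-L,N+L]}G\|\le\varepsilon\big(\|E_{(N/2,N)}G\|+N\|G\|_1\big).$$

For the Dirichlet Laplacian, the analogue of (a) is due to Grieser [9] and Sogge [19]. See [6] for a stationary approach.

### 1.4. The mechanism

On the torus, the error in the local energy balance is at most $\int\|F_N\|_1\|Q_N(\phi u_N)\|_\infty\,dt$. Estimating $Q_N(\phi u_N)$ in $L^\infty$ is an idea from [4].

Up to small tails, only modes within a bounded distance of the cutoff contribute to $Q_N(\phi u_N)$. By (a), the error is then controlled by the dissipation in this thin shell. The energy inequality says only that this dissipation is bounded.

However, the shell is driven by a nonlinearity that is bounded in $L^1_x$. By (b), such a force cannot excite the last shell without exciting the lower shells much more. Since the total dissipation is finite, the dissipation in the last shell tends to zero.

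The spectral shape of the cutoff matters. Let $\mathcal F_N$ be the Fejér kernel and put $G=\cos(Nx_1)\mathcal F_N(x_2)\mathcal F_N(x_3)e_2$. Then $\|G\|_1\le C$, $\|\mathbb PG\|\ge cN$, and the spectrum of $G$ lies on $|k|_\infty=N$. So the analogue of (b) is false for the cubic cutoff $|k|_\infty\le N$. We make no claim about that cutoff or about arbitrary Galerkin bases.

Sections 2 and 3 give the whole proof of Theorems 1, 2 and 4 on the torus. Sections 4–7 treat bounded domains, and Section 8 proves Theorem 3.

## 2. Dissipation in the last shell

Fix $t_0\in(0,T)$ and define
$$d_N(L)=\|\nabla E_{[N-L,N]}u_N\|_{L^2(t_0,T;L^2)}.$$

**Lemma 2.1.** *There are fields $G_N\in L^2L^2$ such that*
$$\|E_{(N/2,N)}G_N\|_{L^2L^2}+N\|G_N\|_{L^2L^1}\le CN, \tag{2.1}$$
*and, for $1\le L\le N/2$,*
$$d_N(L)\le e^{-N^2t_0}\|E_{[N-L,N]}u_0\|+\frac{CL}N+\frac1N\|E_{[N-L,N]}G_N\|_{L^2L^2}. \tag{2.2}$$

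*Proof.* The operator $\mathcal Lh(t)=\int_0^te^{-N^2(t-s)}h(s)\,ds$ has norm at most $N^{-2}$ on $L^2Y$, for every Banach space $Y$. Put $G_N=N^2\mathcal LF_N$. Then $\|G_N\|_{L^2L^1}\le C$ by (1.2). Equation (1.1) gives
$$u_N=e^{-N^2t}P_Nu_0+\mathcal L(N^2-A)u_N-N^{-2}P_NG_N. \tag{2.3}$$

By (1.2), $\|E_{[N/2,N]}u_N\|_{L^2L^2}\le C/N$. Applying $E_{(N/2,N)}$ to (2.3) therefore yields
$$N^{-2}\|E_{(N/2,N)}G_N\|_{L^2L^2}\le2\|E_{(N/2,N)}u_N\|_{L^2L^2}+N^{-1}\|u_0\|\le C/N.$$
This proves (2.1).

On the range of $E_{[N-L,N]}$ we have $\|\nabla w\|\le N\|w\|$ and $\|(N^2-A)w\|\le2LN\|w\|$. Applying this projection to (2.3) gives (2.2). ∎

Consequently, Theorem 4(b), applied to $G_N(t)$ for each $t$, implies
$$d_N(L)\to0\quad\text{as }N\to\infty,\qquad\text{for every fixed }L. \tag{2.4}$$

## 3. The torus

Theorem 4(a) follows from the Cauchy–Schwarz inequality, since the shell $\lambda\le|k|\le\lambda+1$ contains $O(\lambda^2)$ lattice points. Part (b) has a quantitative form.

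**Lemma 3.1.** *For $N\ge64$, $1\le L\le N^{1/2}$ and $G\in L^2(\mathbb T^3;\mathbb R^3)$,*
$$\|E_{[N-L,N+L]}G\|^2\le CLN^{-1/2}\big(\|E_{(N/2,N)}G\|^2+N^2\|G\|_1^2\big).$$

*Proof.* Let $\mathsf p(\xi)=I-\xi\otimes\xi/|\xi|^2$ for $\xi\ne0$, and let $\mathsf p(0)=0$. Define
$$S(\mu)=\sum_{k\in\mathbb Z^3}\int_{S^2}e^{-|k-\mu\omega|^2}\,|\mathsf p(\omega)\hat G(k)|^2\,d\omega .$$
Poisson summation gives
$$\sum_ke^{-|k-\xi|^2}e^{-ik\cdot z}=\pi^{3/2}\sum_{\zeta\in z+2\pi\mathbb Z^3}e^{-|\zeta|^2/4}e^{-i\xi\cdot\zeta}.$$
Hence, with $\mathcal J(\zeta)=\int_{S^2}\mathsf p(\omega)e^{-i\omega\cdot\zeta}d\omega$,
$$S(\mu)=c\iint\sum_{\zeta\in x-y+2\pi\mathbb Z^3}e^{-|\zeta|^2/4}\;G(x)\cdot\mathcal J(\mu\zeta)G(y)\,dx\,dy .$$
The Fourier transform of a smooth density on $S^2$ decays like $|\zeta|^{-1}$, so $|\nabla\mathcal J(\zeta)|\le C(1+|\zeta|)^{-1}$. Thus $|\partial_\mu[\mathcal J(\mu\zeta)]|\le C/\mu$ uniformly in $\zeta$, and
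$$|S'(\mu)|\le C\mu^{-1}\|G\|_1^2 .$$

Define $S_0$ in the same way as $S$, with $\mathsf p(k)$ in place of $\mathsf p(\omega)$. We have $|\mathsf p(k)-\mathsf p(\omega)|\le C|k-\mu\omega|/\mu$ and $|\hat G(k)|\le\|G\|_1$. Hence $|S(\mu)-S_0(\mu)|\le C\mu^{-1}\|G\|_1^2$. With $M=N^{1/2}$ it follows that
$$|S_0(\mu)-S_0(\mu')|\le CN^{-1/2}\|G\|_1^2\qquad\text{for }\mu,\mu'\in[N-2M,N+2M]. \tag{3.1}$$

Integrating over $\omega$ gives
$$S_0(\mu)=\sum_{k\ne0}\frac{\pi}{\mu|k|}\Big(e^{-(|k|-\mu)^2}-e^{-(|k|+\mu)^2}\Big)|\mathsf p(k)\hat G(k)|^2 .$$
In particular $\|E_{[\mu,\mu+1]}G\|^2\le CN^2S_0(\mu)$ for $|\mu-N|\le2M$.

If $\mu'\in[N-2M,N-M]$ and $|k|\notin(N/2,N)$, then $\big||k|-\mu'\big|\ge M$. Therefore
$$\frac1M\int_{N-2M}^{N-M}S_0(\mu')\,d\mu'\le\frac C{MN^2}\|E_{(N/2,N)}G\|^2+Ce^{-M^2/2}\|G\|_1^2 .$$
Together with (3.1), this gives
$$\|E_{[\mu,\mu+1]}G\|^2\le CN^{-1/2}\big(\|E_{(N/2,N)}G\|^2+N^2\|G\|_1^2\big)\qquad\text{for }|\mu-N|\le2M.$$
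Summing over $O(L)$ unit intervals proves the lemma. ∎

**Proof of Theorem 2.** Choose $t_0>0$ so that $\phi=0$ for $t\le t_0$. Lemmas 2.1 and 3.1 give
$$d_N(L)\le CL^{1/2}N^{-1/4} \tag{3.2}$$
for $1\le L\le N^{1/2}$. For larger $L$, the same bound follows from (1.2).

Write (1.1) as $\partial_tu_N-\Delta u_N+F_N+\nabla p_N=Q_NF_N$ and multiply by $\phi u_N$. This gives
$$\iint\phi|\nabla u_N|^2-\mathcal R[u_N,p_N](\phi)=\int\langle F_N,Q_N(\phi u_N)\rangle\,dt. \tag{3.3}$$

Let $m\in\mathbb Z^3$ and $L=1+|m|$. Then
$$Q_N(e^{im\cdot x}u_N)=Q_N\big(e^{im\cdot x}E_{[N-L,N]}u_N\big).$$
This field has spectrum in the shell $N\le|k|\le N+L$, which contains at most $CN^2L^3$ lattice points. Also, $N\le2L|k|$ whenever $k\neq0$ and $|k|\ge N-L$. Hence
$$\|Q_N(e^{im\cdot x}u_N)\|_\infty\le CNL^{3/2}\|E_{[N-L,N]}u_N\|\le CL^{5/2}\|\nabla E_{[N-L,N]}u_N\| .$$
Expanding $\phi$ in a Fourier series and using (1.2), we obtain
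$$\Big|\int\langle F_N,Q_N(\phi u_N)\rangle\,dt\Big|\le C\sum_m(1+|m|)^{5/2}\sup_t|\hat\phi(t,m)|\;d_N(1+|m|). \tag{3.4}$$
By (3.2), the right side is $O(N^{-1/4})$. ∎

**Proof of Theorem 1 on the torus.** The sequence $u_N$ is bounded in $L^{10/3}_{t,x}$, so it converges in $L^3_{t,x}$. By the Calderón–Zygmund inequality, $p_N\to p$ in $L^{3/2}_{t,x}$. Thus $\mathcal R[u_N,p_N](\phi)\to\mathcal R[u,p](\phi)$, and Theorem 2 gives (1.5). ∎

## 4. Stokes quasimodes in a bounded domain

In Sections 4–7, $\Omega$ is a smooth bounded domain with outer normal $n$, and $\|\cdot\|_\Gamma$ is the norm of $L^2(\Gamma)$. A *cutoff for $B(y,\rho)$* is a smooth function $0\le\eta\le1$ that equals $1$ on $B(y,\rho)$, is supported in $B(y,2\rho)$, and satisfies $|\nabla^k\eta|\le C_k\rho^{-k}$.

### 4.1. Standard facts

**(S1)** (Stokes regularity [21, Ch. I].) If $h\in H^1_0$ and $\pi\in L^2$, then
$$\|h\|_{H^2}+\|\nabla\pi\|\le C\big(\|-\Delta h+\nabla\pi\|+\|\operatorname{div}h\|_{H^1}\big)$$
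whenever the right side is finite. In particular $D(A)=H^2\cap V$. Also, $\operatorname{div}$ has a bounded right inverse from mean-zero $L^2$ to $H_0^1$.

**(S2)** We have $H^2\subset C^{1/2}(\overline\Omega)$. Agmon's inequality gives $\|h\|_\infty\le C\lambda^{-1/2}(\|h\|_{H^2}+\lambda^2\|h\|)$ for $\lambda\ge1$.

**(S3)** [15] Harmonic functions satisfy $\|\psi\|_{H^{1/2}(\Omega)}\le C\|\psi\|_\Gamma$ and $\|\nabla\psi\|_\Gamma\le C\|\partial_n\psi\|_\Gamma$.

**(S4)** [7] Let $V^s$, $s\in\mathbb R$, be the Hilbert scale with norms $|w|_s=\|A^{s/2}w\|$. Then $V^s\subset H^s$ for $0\le s\le2$. Moreover $\mathbb P:H^s\to V^s$ is bounded for $0\le s<\frac12$.

**(S5)** (Fractional Hardy inequality.) For all $y\in\mathbb R^3$, $\int q^2|x-y|^{-1}dx\le C\|q\|_{H^{1/2}(\mathbb R^3)}^2$. By extension and scaling, on every ball $B=B(z,r)$,
$$\int_B\frac{q^2}{|x-z|}\le C\iint_{B\times B}\frac{|q(x)-q(x')|^2}{|x-x'|^4}+\frac Cr\int_Bq^2 .$$

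For $w\in D(A)$, define the Stokes pressure $q[w]\in H^1$ by
$$Aw=-\Delta w+\nabla q[w],\qquad\int_\Gamma q[w]=0.$$
It is harmonic.

Let $\Pi:H_0^1\to V$ be the orthogonal projection for the Dirichlet inner product. The field $h-\Pi h$ solves the homogeneous Stokes system with divergence $\operatorname{div}h$. Writing $z\in H$ as $A(A^{-1}z)$, we find
$$\langle h-\Pi h,z\rangle=\langle h,\nabla q[A^{-1}z]\rangle. \tag{4.1}$$
Also $(I-\mathbb P)(h-\Pi h)=(I-\mathbb P)h$. With (S1), these facts give, for $h\in H^2\cap H_0^1$,
$$\|h-\Pi h\|\le C\|(I-\mathbb P)h\|,\qquad\|h-\Pi h\|_{H^2}\le C\|\operatorname{div}h\|_{H^1},\qquad A\Pi h=-\mathbb P\Delta h. \tag{4.2}$$

### 4.2. A multiplier identity

We use multipliers of Rellich and Morawetz type, as in [13, 16] for scalar equations. Let $w\in D(A)$ and $\lambda\ge0$. Put $q=q[w]$ and $g=(A-\lambda^2)w$, so that
$$-\Delta w-\lambda^2w+\nabla q=g. \tag{4.3}$$
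Let $X$ be a smooth vector field on $\overline\Omega$. Put $d=\operatorname{div}X$ and $D_Xw=X\cdot\nabla w+\frac12dw$. We multiply (4.3) by $D_Xw$ and use three facts:

* $\langle w,D_Xw\rangle=0$;
* $\operatorname{div}D_Xw=\partial_jX_k\,\partial_kw_j+\frac12\nabla d\cdot w$;
* $n\cdot D_Xw=0$ on $\Gamma$, because $w=0$ and $n\cdot\partial_nw=\operatorname{div}w=0$ there.

Integration by parts gives
$$\begin{aligned}\int_\Omega\partial_jX_k\,\partial_jw\cdot\partial_kw={}&\frac12\int_\Gamma(X\cdot n)|\partial_nw|^2+\langle g,D_Xw\rangle+\frac14\int_\Omega(\Delta d)|w|^2\\&+\int_\Omega q\Big(\partial_jX_k\,\partial_kw_j+\frac12\nabla d\cdot w\Big).\end{aligned} \tag{4.4}$$
For a smooth convex function $a$, the Cauchy–Schwarz inequality gives
$$|\partial_j\partial_ka\;\partial_kw_j|\le(\Delta a)^{1/2}\big(\partial_j\partial_ka\;\partial_jw\cdot\partial_kw\big)^{1/2}. \tag{4.5}$$

**Lemma 4.1.** *For $w\in D(A)$ and $\lambda\ge0$,*
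$$\|q[w]\|_\Gamma+\|q[w]\|_{H^{1/2}(\Omega)}\le C\|\partial_nw\|_\Gamma, \tag{4.6}$$
$$\|\partial_nw\|_\Gamma^2\le C\|\nabla w\|\big(\|\nabla w\|+\|(A-\lambda^2)w\|\big). \tag{4.7}$$

*Proof.* Let $\psi$ be harmonic with arbitrary smooth mean-zero Neumann data. Since $Aw$ is orthogonal to gradients,
$$\int_\Gamma q\,\partial_n\psi=\langle\nabla q,\nabla\psi\rangle=\langle\Delta w,\nabla\psi\rangle=-\int_\Gamma(n\times\operatorname{curl}w)\cdot\nabla\psi .$$
On $\Gamma$ we have $|\nabla w|=|\partial_nw|$. So (S3) and duality give (4.6).

Next choose $X$ in (4.4) with $X=n$ on $\Gamma$. With Poincaré's inequality this gives
$$\|\partial_nw\|_\Gamma^2\le C\|\nabla w\|(\|\nabla w\|+\|g\|+\|q\|).$$
The term containing $q$ is absorbed by (4.6). ∎

### 4.3. Non-concentration

For $\lambda\ge1$, call $w\in D(A)$ a *$\lambda$-quasimode* if $\|w\|\le1$ and $\|g\|\le\lambda$. By (S1) and Lemma 4.1, a quasimode satisfies
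$$\|\nabla w\|+\|\nabla w\|_\Gamma+\|q\|_\Gamma+\|q\|_{H^{1/2}}\le C\lambda,\qquad\|w\|_{H^2}+\|\nabla q\|\le C\lambda^2. \tag{4.8}$$
Extend $w$ and $g$ by zero. Extend $q$ to $\mathbb R^3$ with $\|q\|_{H^{1/2}(\mathbb R^3)}\le C\lambda$. Boundary values are always taken from inside $\Omega$. Let $\nabla_y^\perp$ denote the part of the gradient tangent to the spheres centered at $y$.

**Lemma 4.2.** *For every $\lambda$-quasimode, every $y\in\mathbb R^3$ and every $\rho\ge1/\lambda$,*
$$\int_{B(y,\rho)}\big(\lambda^2|w|^2+|\nabla w|^2+q^2\big)\le C\lambda^2\rho, \tag{4.9}$$
$$\int_{|x-y|>1/\lambda}\frac{|\nabla_y^\perp w|^2}{|x-y|}\,dx\le C\lambda^2. \tag{4.10}$$
*Moreover,*
$$\|w\|_\infty\le C\lambda,\qquad|w(x)-w(x')|\le C\lambda^{3/2}|x-x'|^{1/2}. \tag{4.11}$$

*Proof.* The bound for $q$ in (4.9) follows from (S5). Set
$$\Sigma=\sup_{y\in\mathbb R^3,\ \rho\ge1/\lambda}\ \rho^{-1}\int_{B(y,\rho)}|w|^2\le\lambda .$$
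Fix $y$ and $\rho\geq1/\lambda$. Take $X=\nabla a$ with $a=(|x-y|^2+\rho^2)^{1/2}$. Then
$$|X|\le1,\qquad0\le d\le3/a\le3\lambda,\qquad|\nabla d|\le Ca^{-2},\qquad\Delta d=-15\rho^4a^{-7}\le0 .$$
With $\partial_r$ the radial derivative about $y$, the left side of (4.4) is
$$\mathcal M=\int\frac{|\nabla_y^\perp w|^2}a+\frac{\rho^2|\partial_rw|^2}{a^3}\ \ge\ \frac c\rho\int_{B(y,\rho)}|\nabla w|^2 .$$

The first two terms on the right of (4.4) are $O(\lambda^2)$ by (4.8). The third is nonpositive. Summing over dyadic annuli gives
$$\int|w|^2a^{-3}\le C\Sigma\rho^{-2}. \tag{4.12}$$
By (4.5), (S5) and (4.12), the pressure term is at most
$$C\Big(\int\frac{q^2}a\Big)^{1/2}\Big[\mathcal M^{1/2}+\Big(\int\frac{|w|^2}{a^3}\Big)^{1/2}\Big]\le C\lambda\big(\mathcal M^{1/2}+\lambda\Sigma^{1/2}\big).$$
Hence $\mathcal M\le C\lambda^2(1+\Sigma^{1/2})$, uniformly in $y$ and $\rho$.

Now multiply (4.3) by $\eta^2w$, where $\eta$ is a cutoff for $B(y,\rho)$. Since $|\nabla\eta|\le C\lambda$ and $\|g\|\le\lambda$, Young's inequality gives
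$$\lambda^2\|\eta w\|^2\le C\int_{B(y,2\rho)}(|\nabla w|^2+q^2)+C\le C\lambda^2\rho\,(1+\Sigma^{1/2}).$$
Thus $\Sigma\le C(1+\Sigma^{1/2})$. It follows that $\Sigma\le C$ and $\mathcal M\le C\lambda^2$. This proves (4.9), and the choice $\rho=1/\lambda$ proves (4.10).

Finally take $\rho=1/\lambda$ and apply (S1) to $(\eta w,\eta q)$. By (4.3) and (4.9),
$$\|\eta w\|_{H^2}+\lambda^2\|\eta w\|\le C\lambda^{3/2}.$$
Since $y$ is arbitrary, (S2) gives the sup bound in (4.11), and the Hölder bound for $|x-x'|\le1/\lambda$. For larger distances the Hölder bound follows from the sup bound. ∎

If $w\in\operatorname{Ran}E_{[\lambda,\lambda+1]}$ and $\|w\|=1$, then $w/3$ is a $\lambda$-quasimode. So (4.11) proves **Theorem 4(a)**.

## 5. Proof of Theorem 4(b) in a bounded domain

We show that a quasimode comes close to its maximal size $\lambda$ at only boundedly many places. We then remove these peaks, at negligible cost in $L^2$, using only frequencies below $\lambda$.

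### 5.1. Counting the peaks

**Lemma 5.1.** *For every $\varepsilon>0$ there is $J(\varepsilon)$ such that, for every $\lambda$-quasimode $w$, the set $\{|w|\ge\varepsilon\lambda\}$ is covered by at most $J(\varepsilon)$ balls of radius $1/\lambda$.*

*Proof.* Otherwise there is a sequence of quasimodes with $1/\lambda$-separated sets $Z\subset\{|w|\ge\varepsilon\lambda\}$ such that $\#Z\to\infty$. Since $\Omega$ is bounded, $\lambda\to\infty$. We suppress the index of the sequence.

**Step 1: choosing a peak.** Construct $Z=Z_0\supset Z_1\supset\cdots$ with
$$\operatorname{diam}Z_{i+1}\le\tfrac18\operatorname{diam}Z_i,\qquad\#Z_{i+1}\ge c\,\#Z_i,$$
where $c>0$ is absolute. Stop at the first singleton $Z_l=\{y\}$. Then $l\to\infty$.

For $i<l$ choose $z_i\in Z_i$ with $r_i=|z_i-y|\ge\frac12\operatorname{diam}Z_i$. Then $r_{i+1}\le r_i/4$ and $r_{l-1}\ge1/\lambda$. In particular the balls $B(z_i,r_i/2)$ are disjoint.

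Consider the measure
$$\begin{aligned}\mathfrak m(B)={}&\int_B\Big(\frac{\mathbf 1_{|x-y|>1/\lambda}|\nabla_y^\perp w|^2+q^2}{|x-y|}+|g|^2+\int_{\mathbb R^3}\frac{|q(x)-q(x')|^2}{|x-x'|^4}dx'\Big)dx\\&+\int_{\Gamma\cap B}\big(|\nabla w|^2+q^2\big).\end{aligned}$$
Its total mass is at most $C\lambda^2$, by (4.8), (4.10) and (S5). So for some $i\le l/2$, writing $z=z_i$, $r=r_i$ and $B=B(z,r/2)$, we have
$$\mathfrak m(B)=o(\lambda^2),\qquad\lambda r\to\infty .$$
Translate and rotate so that $z=0$ and $y=-re_3$. The local form of (S5) gives
$$\frac1r\int_B|\nabla_y^\perp w|^2+\int_B\frac{q^2}{|x|}+\int_B|g|^2+\int_{\Gamma\cap B}(|\nabla w|^2+q^2)=o(\lambda^2). \tag{5.1}$$

**Step 2: transverse derivatives are small near this peak.** Write $\nabla'=(\partial_1,\partial_2)$. Fix $\delta\in(0,\frac14)$ and $R\ge1$, and put $\rho=R/\lambda$. Eventually $\rho\le\delta r$. Let $\eta$ be a cutoff for $B(0,\delta r)$, and apply (4.4) with
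$$X=\eta\nabla a,\qquad a=(x_1^2+x_2^2+\delta^2x_3^2+\rho^2)^{1/2}.$$
The field $X$ is supported in $B$, and $|\nabla^kX|\le C_\delta(|x|+\rho)^{-k}$ for $k\le3$. The function $a$ is convex, and its Hessian satisfies $\nabla^2a(\xi,\xi)\ge\rho^2a^{-3}(\xi_1^2+\xi_2^2)$. Hence
$$\mathcal M':=\int\eta\,\partial_j\partial_ka\;\partial_jw\cdot\partial_kw\ \ge\ \frac c\rho\int_{B(0,\rho)}|\nabla'w|^2,$$
with $c$ independent of $\delta$.

On the support of $\eta$, the direction of $x-y$ differs from $e_3$ by $O(\delta)$. There we have
$$|\nabla a\cdot\nabla w|\le|\nabla'w|+\delta|\partial_3w|\le|\nabla_y^\perp w|+C\delta|\nabla w| .$$
By (4.9) and (5.1), the left side of (4.4) therefore differs from $\mathcal M'$ by at most
$$\frac C{\delta r}\int_{B(0,2\delta r)}|\nabla w|\big(|\nabla_y^\perp w|+\delta|\nabla w|\big)\le C\delta\lambda^2+o(\lambda^2).$$

We now bound the right side of (4.4).

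* The boundary term and $\langle g,D_Xw\rangle$ are $o(\lambda^2)$, by (5.1) and $\|D_Xw\|\le C_\delta\lambda$.
* The term containing $\Delta d$ is at most $C_\delta\rho^{-2}=C_\delta R^{-2}\lambda^2$, by (4.12).
* By (4.5), (4.9), (4.12) and (5.1), the pressure term is at most
$$C_\delta\Big(\int_B\frac{q^2}{|x|}\Big)^{1/2}\Big[(\mathcal M')^{1/2}+\Big(\frac1r\int_B|\nabla w|^2\Big)^{1/2}+\frac1\rho\Big]\le o(\lambda)\big[(\mathcal M')^{1/2}+\lambda\big].$$

We conclude that
$$\limsup\ \frac1{\lambda^2\rho}\int_{B(0,\rho)}|\nabla'w|^2\le C\delta+C_\delta R^{-2}. \tag{5.2}$$

**Step 3: rescaling.** Put $W_\lambda(\xi)=\lambda^{-1}w(\xi/\lambda)$. By Lemma 4.2, a subsequence converges to a field $W$, locally uniformly and weakly in $H^1_{\rm loc}(\mathbb R^3)$. The limit satisfies
$$|W(0)|\ge\varepsilon,\qquad\int_{B(0,R)}|W|^2\le CR\quad(R\ge1). \tag{5.3}$$
Pass to the limit in (5.2), then let $R\to\infty$ and $\delta\to0$ in this order. This gives
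$$\lim_{R\to\infty}\frac1R\int_{B(0,R)}|\nabla'W|^2=0. \tag{5.4}$$

Let $\Psi\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ and $\psi(x)=\Psi(\lambda x)$. Equation (4.3) gives
$$\int(\nabla W_\lambda:\nabla\Psi-W_\lambda\cdot\Psi)\,d\xi=\int_\Omega(g\cdot\psi+q\operatorname{div}\psi)+\int_\Gamma(\partial_nw-qn)\cdot\psi .$$
We have $\|\psi\|=O(\lambda^{-3/2})$, $\|\nabla\psi\|=O(\lambda^{-1/2})$ and $\|\psi\|_\Gamma=O(\lambda^{-1})$. By (5.1), $\|q\|_{L^2(\operatorname{supp}\psi)}=o(\lambda^{1/2})$, and the right side tends to zero. So $\Delta W+W=0$ in all of $\mathbb R^3$.

If $\Delta U+U=0$ in $\mathbb R^3$, the mean of $U$ over $\partial B(\xi_0,t)$ is $U(\xi_0)\sin t/t$. Consequently
$$\int_{B(\xi_0,R)}|U|^2\ge4\pi|U(\xi_0)|^2\int_0^R\sin^2t\,dt.$$
Applied to $U=\nabla'W$, this and (5.4) show that $\nabla'W=0$. Thus $W$ depends only on $\xi_3$. Since $W(0)\ne0$, we get $\int_{B(0,R)}|W|^2\ge cR^2$ for large $R$. This contradicts (5.3). ∎

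### 5.2. Removing the peaks

**Proposition 5.2.** *For every $\varepsilon>0$ and all sufficiently large $\lambda$, the following holds. For every $\lambda$-quasimode $w$ there is $v\in\operatorname{Ran}E_{(\lambda/2,\lambda)}$ with*
$$\|v\|\le\varepsilon,\qquad\|w-v\|_\infty\le4\varepsilon\lambda .$$

*Proof.* It suffices to take an arbitrary sequence of quasimodes with $\lambda\to\infty$ and construct $v$ along a subsequence.

Cover $\{|w|\ge\varepsilon\lambda\}$ as in Lemma 5.1. Pass to a subsequence on which the number of centers $y_i$ is constant, and on which all the numbers $\lambda|y_i-y_j|$ and $\lambda\operatorname{dist}(y_i,\Gamma)$ converge in $[0,\infty]$. Merge centers that stay within $O(1/\lambda)$ of each other. Move onto $\Gamma$ those that stay within $O(1/\lambda)$ of $\Gamma$. We obtain fixed numbers $J$ and $R_0\ge1$ with
$$\{|w|\ge\varepsilon\lambda\}\subset\bigcup_{i=1}^JB(y_i,R_0/\lambda),\qquad\lambda|y_i-y_j|\to\infty\quad(i\ne j).$$
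For each $i$, either $y_i\in\Gamma$ along the whole sequence, or $\lambda\operatorname{dist}(y_i,\Gamma)\to\infty$.

We will choose $s\in[\frac34,1)$, then $R\ge2R_0$, and then take $\lambda$ large. Put $\rho=R/\lambda$. The constants $C$ below do not depend on $s$, $R$ or $\lambda$.

**Step 1: dilating each peak.** Fix $i$ and take $y_i=0$. For an interior center, let $\Phi(x)=sx$. For a boundary center, write $\Omega$ locally as $\{x_3>\gamma(x')\}$ with $\gamma(0)=0$ and $\nabla\gamma(0)=0$, and let
$$\Phi(x)=sx+\big(\gamma(sx')-s\gamma(x')\big)e_3 .$$
For large $\lambda$, the map $\Phi$ sends $U=\Omega\cap B(0,2\rho)$ into $\Omega$, and sends $\Gamma\cap B(0,2\rho)$ into $\Gamma$. Moreover $\det D\Phi=s^3$ and $D\Phi=sI+O(|x|)$, and the higher derivatives of $\Phi$ are uniformly bounded. On $U$ define
$$\tilde w=s\,(D\Phi)^{-1}(w\circ\Phi),\qquad\tilde q=s\,q\circ\Phi,\qquad\tilde g=-\Delta\tilde w-s^2\lambda^2\tilde w+\nabla\tilde q .$$
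The field $\tilde w$ vanishes on $\Gamma$, and it is divergence free by the Piola identity. The chain rule gives
$$|\tilde g|\le C\Big(|g|+|w|+|\nabla w|+\rho\big(|\nabla^2w|+|\nabla q|+\lambda^2|w|\big)\Big)\circ\Phi .$$
So (4.8) and (4.9) imply
$$\begin{gathered}\|\tilde g\|_{L^2(U)}\le CR\lambda,\qquad\big\|\lambda|\tilde w|+|\nabla\tilde w|+|\tilde q|\big\|_{L^2(U)}\le C\lambda\rho^{1/2},\\ \big\||\nabla\tilde w|+|\tilde q|\big\|_{L^2(\Gamma\cap B(0,2\rho))}\le C\lambda.\end{gathered} \tag{5.5}$$

Let $\eta$ be a cutoff for $B(0,\rho)$, and put $h_i=\eta\tilde w\in H^2\cap H_0^1$. Then $\|h_i\|\le C\rho^{1/2}\to0$.

For $|x|\le2R_0/\lambda$, (4.11) gives
$$|w-h_i|\le C((1-s)R_0)^{1/2}\lambda+o(\lambda).$$
Fix $s$ so close to $1$ that this is at most $\varepsilon\lambda$ for large $\lambda$.

For $2R_0/\lambda<|x|\le2\rho$ and large $\lambda$, both $x$ and $\Phi(x)$ lie outside all the balls $B(y_j,R_0/\lambda)$. There $|w|\le\varepsilon\lambda$ and $|h_i|\le2\varepsilon\lambda$. The balls $B(y_i,2\rho)$ are eventually disjoint, so
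$$\Big\|w-\sum_ih_i\Big\|_\infty\le3\varepsilon\lambda. \tag{5.6}$$

**Step 2: $h=h_i$ is nearly an eigenfunction of frequency $s\lambda$.** Put $\sigma=\lambda\rho^{-1/2}=R^{-1/2}\lambda^{3/2}$. For large $\lambda$ we have $R\lambda\le\sigma$. We claim that
$$\|-\Delta h-s^2\lambda^2h+\nabla(\eta\tilde q)\|+\|\operatorname{div}h\|_{H^1}+\lambda^2\|(I-\mathbb P)h\|\le C\sigma. \tag{5.7}$$
The first two bounds follow from (5.5), the product rule, and $\operatorname{div}h=\nabla\eta\cdot\tilde w$.

For the third, let $\psi\in H^1(\Omega)$ have mean zero and $\|\nabla\psi\|\le1$, and put $\zeta=\psi\nabla\eta$. The embeddings of $H^1(\Omega)$ into $L^6(\Omega)$ and $L^4(\Gamma)$ give
$$\|\zeta\|\le C,\qquad\|\nabla\zeta\|\le C\rho^{-1},\qquad\|\zeta\|_\Gamma\le C\rho^{-1/2}.$$
Now $\langle h,\nabla\psi\rangle=-\int_U\tilde w\cdot\zeta$, and
$$s^2\lambda^2\int_U\tilde w\cdot\zeta=\int_U\big(\nabla\tilde w:\nabla\zeta-\tilde q\operatorname{div}\zeta-\tilde g\cdot\zeta\big)-\int_\Gamma(\partial_n\tilde w-\tilde qn)\cdot\zeta .$$
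By (5.5) the right side is $O(\sigma)$. Taking the supremum over $\psi$ proves (5.7).

**Step 3: spectral projection.** By (4.2) and (5.7),
$$\|h-\Pi h\|_{H^2}+\lambda^2\|h-\Pi h\|+\|(A-s^2\lambda^2)\Pi h\|\le C\sigma .$$
Let $v_i=E_{(\lambda/2,\lambda)}\Pi h_i$. Then $\|v_i\|\le\|\Pi h_i\|\to0$.

For $\mu\ge0$ outside $(\lambda/2,\lambda)$ we have $|\mu^2-s^2\lambda^2|\ge c_s(\mu^2+\lambda^2)$. The spectral theorem therefore gives
$$\|(A+\lambda^2)(\Pi h_i-v_i)\|\le C_s\sigma.$$
By (S1) and (S2),
$$\|h_i-v_i\|_\infty\le C_s\lambda^{-1/2}\sigma=C_sR^{-1/2}\lambda .$$
Choose $R$ with $JC_sR^{-1/2}\le\varepsilon$. By (5.6), the field $v=\sum_iv_i$ has the required properties for large $\lambda$. ∎

**Proof of Theorem 4(b).** Let $N\ge L$, and let $w\in\operatorname{Ran}E_{[N-L,N+L]}$ have norm $1/(3L)$. Then $w$ is an $N$-quasimode. For large $N$, take $v$ from Proposition 5.2. Then
$$\langle G,w\rangle=\langle E_{(N/2,N)}G,v\rangle+\langle G,w-v\rangle\le4\varepsilon\big(\|E_{(N/2,N)}G\|+N\|G\|_1\big).$$
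Take the supremum over $w$, and replace $\varepsilon$ by $\varepsilon/(12L)$. ∎

In particular, (2.4) holds in bounded domains.

## 6. The commutator in a bounded domain

Fix $\varphi\in C^\infty(\overline\Omega)$. Constants may now depend on $\varphi$. For $w\in V$ put
$$\mathcal Tw=\Pi(\varphi w),\qquad Kw=\varphi w-\mathcal Tw .$$
The operator $\mathcal T$ is bounded on $V$. The field $Kw$ has the least Dirichlet norm among fields in $H_0^1$ with divergence $w\cdot\nabla\varphi$. So (S1) gives
$$\|\nabla Kw\|\le C\|w\|. \tag{6.1}$$

By (S4) and (4.6), for $a\in D(A)$ and $w\in H$,
$$\Big|\int_\Omega q[a]\,w\cdot\nabla\varphi\Big|\le|\mathbb P(q[a]\nabla\varphi)|_{3/8}\,|w|_{-3/8}\le C\|\partial_na\|_\Gamma\,|w|_{-3/8}. \tag{6.2}$$
By (4.1), for $z\in H$ and $w\in V$,
$$\beta(z,w):=\langle z,Kw\rangle=-\int_\Omega q[A^{-1}z]\,w\cdot\nabla\varphi .$$
The trace theorem gives $\|\partial_na\|_\Gamma\le C|a|_{13/8}$. Hence
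$$|\beta(z,w)|\le C|z|_{-3/8}\,|w|_{-3/8}, \tag{6.3}$$
and $\beta$ extends continuously to $V^{-3/8}\times V^{-3/8}$.

**Lemma 6.1.** *For $N,L\ge1$ and $u\in\operatorname{Ran}P_N$,*
$$\|Q_N\mathcal Tu\|_\infty\le C\|\nabla E_{[N-L,N]}u\|+CL^{-1/8}\|\nabla u\| .$$

*Proof.* For integers $j\ge0$, let $E_j^\pm$ be the spectral projection of $A$ onto
$$(2^j-1)N\le\pm(A-N^2)<(2^{j+1}-1)N .$$
Then $u=\sum_jE_j^-u$ and $Q_N=\sum_kE_k^+Q_N$. Also $E_j^-=0$ unless $2^j\le2N$.

We first note that
$$\|E_k^+\|_{L^2\to L^\infty}\le CN2^{3k/4}. \tag{6.4}$$
If $2^k\le N$, the frequencies of $E_k^+$ lie in $[N,N+2^k]$, and Theorem 4(a) gives the bound $CN2^{k/2}$. If $2^k>N$, (S1) and (S2) give the bound $C(2^kN)^{3/4}$.

Let $w\in\operatorname{Ran}E_j^-$, $z\in\operatorname{Ran}E_k^+$ and $m=\max(j,k)$. Since $A\mathcal Tw=-\mathbb P\Delta(\varphi w)$,
$$\begin{aligned}\langle(A\mathcal T-\mathcal TA)w,z\rangle={}&-\langle2\nabla\varphi\cdot\nabla w+w\Delta\varphi,\,z\rangle\\&+\int q[w]\,z\cdot\nabla\varphi-\int q[A^{-1}z]\,Aw\cdot\nabla\varphi .\end{aligned}$$

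To estimate the pressure terms, apply (4.7) to $w$. Use $\lambda=N$ if $2^j\le N/4$, and $\lambda=0$ otherwise. Apply it also to $A^{-1}z$ with $\lambda=N$. The results are
$$\|\partial_nw\|_\Gamma\le C2^{j/2}\|\nabla w\|,\qquad\|\partial_nA^{-1}z\|_\Gamma\le CN^{-1}\min(2^k,N)^{1/2}\|z\| .$$
We also have $|z|_{-3/8}\le N^{-3/8}\|z\|$ and $|Aw|_{-3/8}\le N^{5/8}\|\nabla w\|$. By (6.2),
$$|\langle(A\mathcal T-\mathcal TA)w,z\rangle|\le C2^{m/8}\|\nabla w\|\,\|z\| .$$
Thus the finite rank operator $Y=E_k^+\mathcal TE_j^-A^{-1/2}$ satisfies $\|AY-YA\|\le C2^{m/8}$ on $H$.

If $m\ge1$, the eigenvalues of $A$ on $\operatorname{Ran}E_k^+$ exceed those on $\operatorname{Ran}E_j^-$ by at least $2^{m-1}N$. The identity
$$Y=\int_0^\infty e^{-tA}(AY-YA)e^{tA}\,dt\qquad\text{on }\operatorname{Ran}E_j^-$$
then gives $\|Y\|\le CN^{-1}2^{-7m/8}$. For $m=0$ the same bound follows from $\|E_0^+\mathcal Tw\|\le N^{-1}\|\nabla\mathcal Tw\|$.

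Since $Q_N$ commutes with $E_k^+$, (6.4) now yields
$$\|Q_N\mathcal Tu\|_\infty\le C\sum_{j,k}2^{3k/4-7\max(j,k)/8}\|\nabla E_j^-u\|\le C\sum_j2^{-j/8}\|\nabla E_j^-u\| .$$
If $2^{j+1}\le L$, the frequencies of $E_j^-$ lie in $[N-L,N]$. Splitting the sum at this point proves the lemma. ∎

## 7. Proof of Theorem 1 in a bounded domain

For $\phi$ supported in a fixed compact time interval, both $\iint\phi|\nabla u_N|^2$ and $\mathcal R[u,p](\phi)$ are continuous in the $C^2$ norm, uniformly in $N$. By linearity and density, it suffices to prove (1.5) for $\phi=\chi(t)\varphi(x)$ with $\chi\in C_c^\infty(t_0,T)$.

Test the equation $\partial_tu_N+Au_N+\mathbb PF_N=Q_NF_N$ with $\chi\mathcal Tu_N$. By the definition of $\Pi$,
$$\langle Au_N,\mathcal Tu_N\rangle=\langle\nabla u_N,\nabla(\varphi u_N)\rangle.$$
We obtain
$$\begin{aligned}\iint\phi|\nabla u_N|^2={}&\mathcal R[u_N,0](\phi)+\int\chi\,\beta(\partial_tu_N,u_N)\,dt\\&+\int\chi\langle F_N,Ku_N\rangle\,dt+\int\chi\langle F_N,Q_N\mathcal Tu_N\rangle\,dt.\end{aligned} \tag{7.1}$$

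**The first term** converges to $\mathcal R[u,0](\phi)$, because $u_N\to u$ in $L^3_{t,x}$.

**The fourth term** is at most $C(d_N(L)+L^{-1/8})$ in absolute value, by (1.2) and Lemma 6.1. Let $N\to\infty$ using (2.4), and then let $L\to\infty$. This shows that the term tends to zero.

**The third term** converges to $\int\chi\langle F,Ku\rangle\,dt$, where $F=u\cdot\nabla u-f$. Indeed, $F_N\rightharpoonup F$ in $L^{4/3}L^{6/5}$. Also $u_N\to u$ in $L^4H$, so $Ku_N\to Ku$ in $L^4L^6$ by (6.1).

**The second term** is handled by fractional regularity in time, in the spirit of [11]. Since $V^{13/8}\subset L^\infty$, (1.1) and (1.2) show that $\partial_tu_N$ is bounded in $L^2V^{-13/8}$. By interpolation, $u_N\to u$ in $L^2V^{7/8}$. Plancherel's theorem and the Cauchy–Schwarz inequality give
$$\|y\|^2_{\dot H^{1/2}(\mathbb R;V^{-3/8})}\le C\|y\|_{L^2(\mathbb R;V^{7/8})}\,\|\partial_ty\|_{L^2(\mathbb R;V^{-13/8})} .$$
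Hence $\chi_1u_N\to\chi_1u$ in $H^{1/2}(\mathbb R;V^{-3/8})$ for every $\chi_1\in C_c^\infty(0,T)$.

By (6.3) and Plancherel's theorem, the form $\mathcal B(a,b)=\int\beta(\partial_ta,b)\,dt$ extends to a bounded bilinear form on that space. Take $\chi_1=1$ near $\operatorname{supp}\chi$. Then the second term equals $\mathcal B(\chi_1u_N,\chi u_N)$, and it converges to $\mathcal B(\chi_1u,\chi u)$.

By (1.3), $\partial_tu\in L^{4/3}_{\rm loc}(0,T;L^{6/5})$. Also $Ku\in L^4L^6$. Mollifying $u$ in time therefore shows that
$$\mathcal B(\chi_1u,\chi u)=\int\chi\langle\partial_tu,Ku\rangle\,dt.$$

Finally, $Ku\in H_0^1$ is orthogonal to $V$ for the Dirichlet inner product, and $\operatorname{div}Ku=u\cdot\nabla\varphi$. So for almost every $t$,
$$\langle\partial_tu+F,Ku\rangle=\langle\Delta u-\nabla p,Ku\rangle=\int_\Omega p\,u\cdot\nabla\varphi .$$
The right side of (7.1) therefore converges to $\mathcal R[u,p](\phi)$. ∎

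## 8. Proof of Theorem 3

Let $u_N$ now denote the step function equal to $u^{j,\theta}$ on $((j-1)\tau,j\tau)$. Let $v_N$ be the piecewise linear interpolant of the $u^j$. With $F_N=u_N\cdot\nabla u_N$,
$$\partial_tv_N+Au_N+P_NF_N=0 .$$

**Energy and compactness.** Let $\mathcal E_N$ be the piecewise linear interpolant of $\frac12|u^j|^2$. Pointwise,
$$\partial_tv_N\cdot u_N=\partial_t\mathcal E_N+(\theta-\tfrac12)\tau|\partial_tv_N|^2. \tag{8.1}$$
Put $\nu_N=|\nabla u_N|^2+(\theta-\frac12)\tau|\partial_tv_N|^2$. Testing with $u_N$ gives, as in [2],
$$\tfrac12\|u^j\|^2+\int_0^{j\tau}\!\!\int_\Omega\nu_N=\tfrac12\|u^0\|^2 .$$
So (1.2) holds, and both $\tau\partial_tv_N$ and $u_N-v_N$ tend to zero in $L^2H$.

We have $u^j=\theta^{-1}u^{j,\theta}-\frac{1-\theta}\theta u^{j-1}$, where $\frac{1-\theta}\theta<1$. Since $u_0\in V$, Young's convolution inequality shows that $v_N$ and $\tau\partial_tv_N$ are bounded in $L^2V$. Also $\partial_tv_N$ is bounded in $L^2V^{-13/8}$.

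The Aubin–Lions lemma gives precompactness in $L^2H$. The usual passage to the limit shows that every limit $u$ is a Leray–Hopf solution. Along a convergent sequence, $\mathcal E_N\to\frac12|u|^2$ in $L^1_{t,x}$.

**The last shell.** Consider the scalar scheme $(y^j-y^{j-1})/\tau+N^2y^{j,\theta}=h^j$, and put $\kappa=N^2\tau$. Then
$$y^j=\alpha y^{j-1}+\frac{\tau h^j}{1+\theta\kappa},\qquad y^{j,\theta}=\frac{y^{j-1}+\theta\tau h^j}{1+\theta\kappa},\qquad\alpha=\frac{1-(1-\theta)\kappa}{1+\theta\kappa}.$$
We have $1-|\alpha|\ge\min(\kappa,2)/(1+\theta\kappa)$. So for $y^0=0$, the map $(h^j)\mapsto(y^{j,\theta})$ is a convolution whose kernel has $\ell^1$ norm at most
$$\frac{\theta\tau}{1+\theta\kappa}+\frac\tau{(1+\theta\kappa)\min(\kappa,2)}\le\frac2{N^2}.$$
For $h=0$ and $y^0=1$, the energy identity gives $N^2\tau\sum_j|y^{j,\theta}|^2\le\frac12$.

In (2.3), replace $\mathcal L$ by this convolution and $e^{-N^2t}$ by this homogeneous solution. The proof of Lemma 2.1 then gives (2.1) and (2.2), without the factor $e^{-N^2t_0}$. Since $\|E_{[N-L,N]}u_0\|\to0$, (2.4) still holds. So the truncation errors tend to zero: by (3.4) and dominated convergence on the torus, and by Lemma 6.1 in a bounded domain.

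**The local energy balance.** Test as in Sections 3 and 7, and use (8.1). Identities (3.3) and (7.1) hold with three changes:

* $\nu_N$ replaces $|\nabla u_N|^2$;
* $\mathcal E_N\,\partial_t\phi$ replaces $\frac12|u_N|^2\partial_t\phi$;
* in (7.1), $\beta(\partial_tv_N,u_N)$ replaces $\beta(\partial_tu_N,u_N)$.

The argument of Section 7 applies to $\int\chi\,\beta(\partial_tv_N,v_N)\,dt$. On each time step, $u_N-v_N$ is a bounded scalar multiple of $\tau\partial_tv_N$. So (6.3) gives
$$\int|\beta(\partial_tv_N,u_N-v_N)|\,dt\le C\tau\|\partial_tv_N\|^2_{L^2V^{-3/8}}\le C\|\partial_tv_N\|_{L^2V^{-13/8}}\|\tau\partial_tv_N\|_{L^2V^{7/8}} .$$
The last factor tends to zero, by interpolation between $L^2H$ and $L^2V$.

Hence $\iint\phi\,\nu_N\to\mathcal R[u,p](\phi)$ for every test function $\phi$. Since $\nu_N\ge|\nabla u_N|^2$, lower semicontinuity gives (1.4). ∎
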